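# The ρ-invariant and topological equivalence of representations of cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to equivariant homeomorphism, all real representations of a finite cyclic group that have a nonzero fixed vector. The criterion is that a difference of Atiyah–Bott ρ-invariants lies in an explicit lattice of characters. In particular, this determines stable topological equivalence for every finite cyclic group. The criterion has no K-theoretic indeterminacy, and it corrects several published computations.

## 1. Introduction

Write $V\sim V'$ if the real representations $V,V'$ of a finite cyclic group $G$ are equivariantly homeomorphic. A representation is *free* if $G$ acts freely away from $0$.

### Previous results

If $4\nmid|G|$, then $V\sim V'$ implies $V\cong V'$ (Hsiang–Pardon [HsP], Madsen–Rothenberg [MR]). Cappell and Shaneson constructed the first non-isomorphic examples [CS1] and solved the stable problem rationally [CS2]. Six-dimensional examples are studied in [CSSW], and a classification for $2$-groups was announced in [CSSWW].

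The most general results are those of Hambleton and Pedersen [HP1, HP2]. For free $V_1,V_2$, they reduce the question whether $V_1\oplus W\sim V_2\oplus W$ to the vanishing of a transfer in bounded surgery theory. Their Theorem C gives a criterion when $W$ contains a trivial summand and a sign summand. It has three conditions:

1. a stable normal cobordism condition;
2. the existence of a similarity over the subgroup of index two;
3. the vanishing of a Reidemeister torsion modulo a double coboundary in bounded K-theory.

The indeterminacy in (3) involves class groups. They evaluate it for $2$-groups, and for $C_{4q}$ with $q$ odd under a class number hypothesis.

### The new criterion

Let $4\mid|G|$ and let $\chi$ be a faithful character. Write a free representation as $V=\chi^{a_1}\oplus\dots\oplus\chi^{a_k}$ with all $a_i\equiv1\pmod 4$. Put
$$\rho_V(g)=\prod_{i=1}^k\frac{\chi^{a_i}(g)+1}{\chi^{a_i}(g)-1}\quad(g\ne1),\qquad \rho_V(1)=0 .$$

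Let $K=\langle s\rangle$ have order $2m$, let $\psi(s)=e^{\pi i/m}$, and let $\varepsilon=\pm1$. Put $d(j)=m/\gcd(j,m)$. Define $\mathcal N_\varepsilon(K)$ to be the set of virtual characters $\sum_{j \bmod 2m}x_j\psi^j$ satisfying the following conditions.

* **(N1)** $x_{j+m}=-x_j$ and $x_{-j}=\varepsilon x_j$.
* **(N2)** $8\mid x_j$ if $d(j)\le2$.
* **(N3)** The parity $r_d\in\{0,1\}$ of $x_j$ depends only on $d=d(j)$. Moreover $r_d=r_{dp}$ whenever $p$ is prime, $dp\mid m$, and $-1$ is a power of $p$ modulo the prime-to-$p$ part of $d$.
* **(N4)** $\sum_{0<j<m/2,\ d(j)=d}(x_j-r_d)\equiv0\pmod4$ for each divisor $d>2$ of $m$.

By Proposition 3.2, this is a group and does not depend on $s$. Let $\mathcal K(W)$ be the set of subgroups $K\le G$ whose generators have $-1$ as an eigenvalue on $W$. Put
$$\Lambda_\varepsilon(W)=\sum_{K\in\mathcal K(W)}\operatorname{Ind}_K^G\mathcal N_\varepsilon(K).$$

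**Theorem 1.** *Let $G$ be cyclic of order divisible by $4$. Let $V_1,V_2$ be free representations of real dimension $2k$, and let $W$ be any representation with $W^G\neq0$. Then*
$$V_1\oplus W\sim V_2\oplus W\iff\rho_{V_1}-\rho_{V_2}\in\Lambda_{(-1)^k}(W).$$

This single condition replaces (1)–(3), and it can be checked by linear algebra over $\mathbb Z$. It involves no class groups, and $W$ need not contain a sign summand. When $W^G=0$ the condition remains necessary, but I do not obtain a sufficient condition in that case.

For $D\le G$, let $V(D)$ be the sum of the irreducible summands of $V$ with kernel $D$. Put $V_{>D}=\bigoplus_{D'>D}V(D')$.

**Corollary 2.** *Let $G$ be any finite cyclic group and suppose $V^G\ne0$. Then $V\sim V'$ if and only if, for every $D\le G$:*

* *$V(D)\cong V'(D)$, if $4\nmid[G:D]$;*
* *$V(D)$ and $V'(D)$ have the same dimension and satisfy the condition of Theorem 1 for $G/D$ with $W=V_{>D}$, if $4\mid[G:D]$.*

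Adding the regular representation to both sides gives the stable classification for all finite cyclic groups.

The main step is Theorem 4.1, which computes the kernel of the bounded transfer. Section 6 works out two families of examples. The answers disagree with Theorems C, D and E of [HP2], and Section 7 explains why.

## 2. Tools

Throughout, $L_*$ denotes quadratic $L^{\langle-\infty\rangle}$-theory, $n$ is even, and $\varepsilon=(-1)^{n/2}$. For a finite cyclic group $D$, let $\operatorname{Sign}:L_n(\mathbb ZD)\to R(D)$ be the multisignature, with values in the complex character ring. It commutes with induction and restriction.

Let $\kappa\in L_n(\mathbb ZD)$ be the image of the Arf generator of $L_2(\mathbb Z)$ if $n\equiv2\pmod4$, and put $\kappa=0$ otherwise. Write $G_{\rm odd}$ for the odd part of $G$.

We use the following known facts.

**(A) Negative K-theory** [Ca]. The group $K_{-1}(\mathbb ZD)$ is finitely generated and free abelian, and $K_{-i}(\mathbb ZD)=0$ for $i\ge2$. The negative K-groups of $\mathbb Z_pD$ and of semisimple rings vanish. Thus $L_*=L_*^{\langle-1\rangle}$ for $\mathbb ZD$, and $L_*=L^p_*$ for the other rings.

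**(B) Projective L-groups** [Ba; HT; W1, §13A]. The group $L_n^p(\mathbb ZD)$ is detected by the multisignature and the Arf invariant. We have $L_1^p(\mathbb ZD)=0$, and $L_3^p(\mathbb ZD)=0$ if $|D|$ is odd. If $|D|$ is even, both maps
$$H_1(D;L_2(\mathbb Z))\to L_3^p(\mathbb ZD)\to L_3(\mathbb ZC_2)=\mathbb Z/2$$
are isomorphisms. In particular, $L_*^p(\mathbb ZD)\to L_*(\mathbb ZD)$ is injective.

**(C) Localization** [R1, R2, W2]. For each of the involutions used below there is a natural exact sequence
$$L_i(\mathbb ZD)\to L_i(\mathbb QD)\to\bigoplus_pL_i(\mathbb Z_pD\to\mathbb Q_pD)\to L_{i-1}(\mathbb ZD)\to L_{i-1}(\mathbb QD).$$
The L-groups of $\mathbb Z_pD$ are unchanged on dividing by the radical, and odd projective L-groups of semisimple rings vanish.

Hence an even-dimensional rational class is integral exactly when it is integral at every prime. Also, $L_{\rm odd}(\mathbb ZD)$ is generated by the images of the boundary maps $\partial_p$ from $L_{\rm even}(\mathbb Q_pD)$. These local Witt groups are killed by $8$.

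**(D) Homology and products** [DL, HP3]. Let $h_*^G$ be the equivariant homology theory with $h^G_*(G/D)=L_*(\mathbb ZD)$. For the bounded category $\mathcal C_W=\mathcal C_{W,G}(\mathbb Z)$ we have $L_*(\mathcal C_W)=\tilde h^G_*(S^W)$. There are corresponding theories with other coefficient rings, and $\partial_p$ is a map of homology theories.

Crossing a controlled surgery problem with a compact smooth $G$-manifold $M$, oriented as a manifold, gives a natural transformation of homology theories
$$\times[M]:h_i^G(X)\to h^G_{i+\dim M}(X\times(M,\partial M)).$$
The target is twisted by the character through which $G$ acts on the orientation of $M$. These products are associative and commute up to sign. They are compatible with induction, with passage to $\partial M$, and with restriction to invariant submanifolds of codimension zero. Finite $G$-sets give the action of the Burnside ring.

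For a representation $W$ and a pointed $G$-complex $Z$, write
$$u_W:\tilde h^G_i(Z)\to\tilde h^G_{i+\dim W}(Z\wedge S^W),\qquad a_W:\tilde h^G_i(Z)\to\tilde h^G_i(Z\wedge S^W)$$
for the product with the disc of $W$ and for the map induced by $S^0\subset S^W$. When $Z=S^0$, the map $u_W$ is the bounded transfer. When the action on $W$ is trivial, it is the suspension isomorphism.

If $G$ acts linearly on $\mathbb{CP}^2$, then $\times[\mathbb{CP}^2]$ followed by projection to $X$ is an isomorphism. It suffices to check this on orbits. There it is the surgery transfer of a $\mathbb{CP}^2$-bundle with homotopically trivial fibre transport, so it is the usual periodicity isomorphism by [LR].

**(E) The sign representation** [W1, §12C; R3]. Let $K=\langle s\rangle$ have even order, let $J=\langle s^2\rangle$, and let $\sigma$ be the real sign representation of $K$. For either orientation character, the kernel of $u_\sigma$ on $L_i(\mathbb ZK)$ is the image of $L_i(\mathbb ZJ;s)$ under extension of scalars. Here $L_i(\mathbb ZJ;s)$ is the L-group of forms on $\mathbb ZJ$-modules with values in $s\mathbb ZJ\subset\mathbb ZK$. This is the Browder–Livesay–Wall exact sequence.

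**(F) Reduction to surgery** [HP0; HP1, §3]. Let $V_1,V_2$ be free of dimension $n$. Then $V_1\oplus W\sim V_2\oplus W$ if and only if there are a $G$-homotopy equivalence $S(V_2)\to S(V_1)$ and a normal cobordism from its quotient to the identity, whose obstruction $x\in L_n^h(\mathbb ZG)$ has zero transfer in $L^h_{n+\dim W}(\mathcal C_W)$.

**(G) The ρ-invariant** [AB, §7; W1, §14]. For any such normal cobordism from a homotopy equivalence of degree one, $\operatorname{Sign}x=\pm(\rho_{V_1}-\rho_{V_2})$ on $G\smallsetminus\{1\}$. Two free representations of a cyclic group of odd order with the same dimension and the same $\rho$ are isomorphic as oriented representations.

## 3. Subgroups of index two

In this section $K=\langle s\rangle$ has order $2m$ and $J=\langle s^2\rangle$. We consider forms on $\mathbb ZJ$-modules with values in $\nu\mathbb ZJ$, where $\nu\in\{1,s\}$ and $\bar s=s^{-1}$.

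If $\nu=s$, put $\delta=s+\varepsilon s^{-1}$. If $\nu=1$, put $\delta=1$ for $\varepsilon=1$, and $\delta=s^2-s^{-2}$ for $\varepsilon=-1$.

We have $\mathbb QJ=\prod_{d\mid m}\mathbb Q(\zeta_d)$. For $d>2$, the $d$-component of a class in $L_n(\mathbb QJ;\nu)$ has the form $\delta h_d$ with $h_d$ hermitian. Let $r_d\in\{0,1\}$ be its rank modulo $2$. For $d\le2$, the component is a symmetric or skew form over $\mathbb Q$, and we put $r_d=0$.

**Lemma 3.1.** *A class in $L_n(\mathbb QJ;\nu)$ comes from $L_n(\mathbb ZJ;\nu)$ if and only if:*

1. *its symmetric components with $d\le 2$ are multiples of $E_8$;*
2. *the $r_d$ satisfy the equalities in (N3);*
3. *for $d>2$, the class $h_d-r_d\langle1\rangle$ is Witt trivial at every finite place.*

*Moreover, $\bigoplus_p\ker(L_n(\mathbb Z_pJ)\to L_n(\mathbb Q_pJ))$ is generated by the image of $\kappa$ at $p=2$.*

*Proof.* Condition (1) is necessary, as one sees by projecting $\mathbb ZJ$ to $\mathbb Z$. Assume it, and recall that $E_8$ is hyperbolic over every $\mathbb Q_p$.

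The ring $\mathbb Z_pJ$ is a product of local rings $B$. There is one for each divisor $d_0$ of $m$ prime to $p$ and each prime of $\mathbb Q(\zeta_{d_0})$ over $p$, and $B\otimes\mathbb Q=\prod_i\mathbb Q_p(\zeta_{d_0p^i})$. The involution preserves $B$ exactly when $-1$ is a power of $p$ modulo $d_0$. Factors that are not preserved have zero L-groups, both integrally and rationally. So let $B$ be preserved.

Suppose $d_0>2$. The involution is nontrivial on the residue field, and $\delta$ is a unit of $B$. Hence $L_n(B;\nu)=\mathbb Z/2$, generated by $\langle\delta\rangle$. Integrality at $B$ therefore says that the $r_{d_0p^i}$ are all equal and that (3) holds at these places.

Suppose $d_0\le2$. If $B$ has a symmetric component with $d\le2$, then $L_n(B;\nu)\cong L_0(\mathbb Z_p)$, and this injects into the Witt group of that component. Otherwise $L_n(B;\nu)=L_2(\mathbb F_p)$. This group is zero for odd $p$. For $p=2$ it is generated by the skew Arf form over $\mathbb Z_2$, because either $\nu=1$ or $B=\mathbb Z_2$. That form is rationally hyperbolic. In all cases, given (1), integrality at $B$ says that the class vanishes over $B\otimes\mathbb Q$.

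Now apply (C). The last assertion follows from the same list of cases. ∎

**Proposition 3.2.**

(a) *The kernel of $\operatorname{Sign}$ on $L_n(\mathbb ZJ)$ is $\{0,\kappa\}$.*

(b) *A class $y\in L_n(\mathbb ZJ)$ lies in $L_n^p(\mathbb ZJ)$ if and only if $\operatorname{Sign}y\in2R(J)$.*

(c) *The kernel of $u_\sigma$ on $L_n(\mathbb ZK)$ has image $\mathcal N_\varepsilon(K)$ under $\operatorname{Sign}$.*

*Proof.* We use Landherr's theorem [Sc, Ch. 10]. Hermitian Witt classes over $\mathbb Q(\zeta_d)$ that vanish at all finite places are classified by their signatures. The signatures that occur are the families of even integers whose sum is divisible by $4$. The last condition is the product formula for the discriminant.

(a) If $\operatorname{Sign}y=0$, then all $r_d$ vanish, so $y$ is rationally trivial. By (C) and the last assertion of Lemma 3.1, $y\in\{0,\kappa\}$.

(b) Projective $\mathbb ZJ$-modules have constant rank, and the rank of a nonsingular quadratic form over $\mathbb Z$ is even. This gives one direction.

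Conversely, suppose all $r_d$ vanish. The rational class is then represented on a free module, and it is hyperbolic at every prime. Choose a lattice in this module, and replace it by a hyperbolic lattice at $2$ and at the finitely many other primes where it is not unimodular. This gives an element of $L_n^p(\mathbb ZJ)$ with the same multisignature as $y$. Now use (a).

(c) We use (E). The multisignature of a form extended from $L_n(\mathbb ZJ;s)$ satisfies (N1). For $0<j<m/2$, the number $\psi^j(\delta)$ is $2\cos(\pi j/m)$ or $2i\sin(\pi j/m)$, and the cosine and sine are positive. So, up to one overall sign, the $x_j$ with $0<j<m/2$ and $d(j)=d$ are the signatures of $h_d$. By Landherr's theorem, conditions (1), (2), (3) of Lemma 3.1 can be realized exactly when (N2), (N3), (N4) hold. ∎

**Lemma 3.3.** *Let $y\in L_n(\mathbb ZK)$ satisfy $\operatorname{Res}_Jy=0$. Then $u_\sigma y$ has finite order. If also $u_\sigma^2y=0$, then $u_\sigma y=0$.*

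*Proof.* The cofibration $(K/J)_+\to S^0\to S^\sigma$ gives $u_\sigma y=a_\sigma\theta$ with $\theta\in L_{n+1}(\mathbb ZK^-)$. Here $\mathbb ZK^-$ has the involution $\bar s=-s^{-1}$. By (C), $\theta$ has finite order.

Suppose $u_\sigma^2y=0$. Then $a_\sigma u_\sigma\theta=0$, so $u_\sigma\theta$ is induced from $J$. Since $u_\sigma$ is invertible over $J$, we may change $\theta$ by an induced class so that $u_\sigma\theta=0$. By (E) and (C), $\theta$ is now a sum of classes $\partial_p\beta$, where each $\beta$ is extended from a form with values in $s\mathbb Q_pJ$.

On the factor of $\mathbb Q_pK$ where $s^2=1$, the involution interchanges two fields, so the Witt group is zero. On the remaining factors $1+s$ is a unit, and
$$(1+s)\overline{(1+s)}=s-s^{-1}.$$
Thus $\beta$ is isometric there to $(s-s^{-1})\beta$, which is extended from a form with values in $\mathbb Q_pJ$. Hence $\theta$ is induced from $L_{n+1}(\mathbb ZJ)$, and $a_\sigma\theta=0$. ∎

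**Lemma 3.4.** *Let $\lambda=\sigma\oplus\sigma$, and let $y\in L_n(\mathbb ZK)$ satisfy $\operatorname{Res}_Jy=0$. After possibly adding $\kappa$ to $y$, we have $u_\lambda y=a_\lambda y'$ for some $y'\in L_{n+2}(\mathbb ZK)$.*

*Proof.* The obstruction is $y\times[S(\lambda)]$. The homotopy orbit space of $S(\lambda)$ is $B\pi$, where $\pi=J\times\mathbb Z$ and the generator of $\mathbb Z$ maps to $s\in K$. There are exact sequences
$$0\to L_{i}(\mathbb ZJ)\to h^K_{i}(S(\lambda))\to L_{i-1}(\mathbb ZJ)\to0.\tag{3.1}$$
They are split by assembly to $L_{i}(\mathbb Z\pi)$ followed by the projection $\pi\to J$.

The obstruction maps to $\operatorname{Res}_Jy=0$ in $L_n(\mathbb ZJ)$. It therefore equals the projection to $L_{n+1}(\mathbb ZJ)$ of the circle bundle transfer of $y$. The complex underlying that transfer is the mapping cone of an endomorphism, so its class in $K_{-1}$ is zero. Hence the obstruction lies in $L^p_{n+1}(\mathbb ZJ)$.

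By (B), this group vanishes unless $n\equiv2\pmod 4$ and $|J|$ is even. In that case it has order two. It is generated by $\kappa\times[S(\lambda)]$, because the fibre circle represents $(s^{-2},2)\in\pi$, which projects to a generator of $J$. ∎

## 4. The kernel of the bounded transfer

**Theorem 4.1.** *For every finite cyclic group $G$, every representation $W$ and every even $n$,*
$$\operatorname{Sign}\bigl(\ker(u_W:L_n(\mathbb ZG)\to L_{n+\dim W}(\mathcal C_W))\bigr)=\Lambda_\varepsilon(W).$$

If $K\in\mathcal K(W)$, then $W|_K$ contains $\sigma$. So $u_\sigma y=0$ implies $u_W\operatorname{Ind}_K^Gy=0$. By Proposition 3.2(c), this proves the inclusion $\supseteq$.

For the other inclusion we may replace $W$ by $W\oplus W$. We therefore assume that $W$ is a sum of complex characters. **Until the last step of the proof, all abelian groups are localized at $2$.**

As in [HP1], we isolate a top component using the Burnside ring. Put
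$$e=\prod_{p\,\mid\,|G|,\ p\text{ odd}}\Bigl(1-\tfrac1p[G/G^p]\Bigr),$$
where $G^p$ is the subgroup of index $p$. This idempotent acts as zero on $h_*^G(G/D\times X)$ unless $D\supseteq G_{\rm odd}$. Note that the subgroups containing $G_{\rm odd}$ form a chain.

### Cancelling summands of $W$

**Lemma 4.2.** *Let $G_{\rm odd}\le K\le G$. Let $Z$ be a pointed $G$-complex that is $D$-contractible whenever $G_{\rm odd}\le D<K$. If $\omega$ is a character of $G$ with $\omega^2|_K\ne1$, then $u_\omega$ is injective on $e\tilde h^G_*(Z)$.*

*Proof.* Let $P=\mathbb P(\omega^{-1}\oplus1\oplus\omega)\cong\mathbb{CP}^2$. The tangent representations $T_1,T_2,T_3$ at the three coordinate points are
$$\omega\oplus\omega^2,\qquad\omega^{-1}\oplus\omega,\qquad\omega^{-2}\oplus\omega^{-1}.$$
Each contains $\omega$ as a real summand.

Every other point of $P$ has isotropy group $D\subseteq\ker\omega^2$, so $D\not\supseteq K$. For such $D$ we have $e\tilde h_*^G(Z\wedge (G/D)_+)=0$. Collapsing the complement of three small discs therefore gives
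$$e\tilde h^G_*(Z\wedge P_+)\cong\bigoplus_{i=1}^3e\tilde h_*^G(Z\wedge S^{T_i}).$$
This isomorphism sends $\xi\times[P]$ to $(u_{T_i}\xi)_i$. If $u_\omega\xi=0$, then $\xi\times[P]=0$, and so $\xi=0$ by the periodicity in (D). ∎

### A divisibility lemma

Let $Q=G/J$ be a nontrivial $2$-group, and let $\lambda$ be a character of $G$ with kernel $J$. Then $E=S(\infty\lambda)$ is a model for $EQ$. For $x\in L_n(\mathbb ZG)$ and $b\geq1$, let
$$\tau_b(x)\in h^G_{n+2b-1}(E)$$
be the image of $x\times[S(b\lambda)]$. Equivalently, one maps $u_\lambda^bx$ to $\tilde h^G_*(S^{\infty\lambda})$ and applies the boundary map of $E_+\to S^0\to S^{\infty\lambda}$.

The map $\tau_b$ vanishes on classes induced from $J$, because $S^{\infty\lambda}$ is $J$-contractible. Also,
$$u_\lambda x=a_\lambda x'\quad\Longrightarrow\quad\tau_2(x)=\tau_1(x').\tag{4.1}$$

**Lemma 4.3.** *If $\tau_1(x)=0$, then $\operatorname{Res}_Jx\in|Q|\,L_n(\mathbb ZJ)$.*

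*Proof.* Consider the spectral sequence
$$E^2_{i,j}=H_i(Q;L_j(\mathbb ZJ))\Longrightarrow h^G_{i+j}(E).$$
The action on the coefficients is trivial. The leading term of $\tau_1(x)$ is the class of $\operatorname{Res}_Jx$ in $E^2_{1,n}=L_n(\mathbb ZJ)/|Q|$. It suffices to show that no differential hits this group. A possible source has $i>0$ and $i+j$ even.

*Sources with $i,j$ odd.* By (C), these classes come via the maps $\partial_p$ from odd columns of the corresponding spectral sequences for $\mathbb Q_pJ$. Those spectral sequences have only even rows, so their differentials change the parity of the column.

We show that no $d_r$ leaves an odd column there. We use induction on $r$, for all $G$ with the given $J$ simultaneously. By the inductive hypothesis, the even columns of $E^r$ are subgroups of those of $E^2$.

Embed $G$ with index $8$ in a cyclic group $\hat G$, and put $\hat Q=\hat G/J$. For a trivial module $A$, the map $H_i(Q;A)\to H_i(\hat Q;A)$ is injective for even $i$, and is induced by multiplication by $8$ for odd $i$. Since $8$ kills $L_*(\mathbb Q_pJ)$, the map on $E^r$ is injective on even columns and zero on odd columns. Naturality forces $d_r=0$ on odd columns. So all sources with $i,j$ odd are permanent cycles.

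*Sources with $i,j$ even.* Here $E^2_{i,j}$ is the $|Q|$-torsion of $L_j(\mathbb ZJ)$, which is $\{0,\kappa\}$ by Proposition 3.2(a). So we may assume $j\equiv2\pmod4$.

Use the assembly map $H_*(X_{hG};\mathbf L(\mathbb Z))\to h_*^G(X)$ and the summand $\Sigma^jH\mathbb F_2$ of $\mathbf L(\mathbb Z)_{(2)}$. They map the mod $2$ homology spectral sequence of $J\to G\to Q$ to ours. Its bottom row maps onto the sources in question.

If $|J|$ is odd, these sources are therefore permanent cycles. Suppose $|J|$ is even. Since $G$ is cyclic,
$$d_2:H_i(Q;\mathbb F_2)\to H_{i-2}(Q;H_1(J;\mathbb F_2))$$
is an isomorphism. By (B), the map $H_1(J;\mathbb F_2)\to L_{j+1}(\mathbb ZJ)$ is split injective. So our $d_2$ is injective on $E^2_{i,j}$, and its target is in an even column. Hence $E^3_{i,j}=0$, and these sources cannot hit $E_{1,n}$ either. ∎

### Descent

**Proposition 4.4.** *Let $G_{\rm odd}\le J<K\le G$ with $[K:J]=2$. Suppose that $y\in eL_n(\mathbb ZK)$ and that $x=\operatorname{Ind}_K^Gy$ satisfies $u_Wx=0$. Then*
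$$y=y_0+\operatorname{Ind}_J^Kz,\qquad u_\sigma y_0=0,\qquad z\in eL_n(\mathbb ZJ).$$
*If $K\notin\mathcal K(W)$, one can take $y_0=0$.*

*Proof.* It suffices to find such a decomposition with $z\in L_n(\mathbb ZJ)$, since we can then apply $e$. Let $\lambda$ be a character of $G$ with kernel $J$, so that $\lambda|_K=\sigma\oplus\sigma$.

*Step 1: the classes $\tau_b(x)$ vanish.* A character $\omega$ is nontrivial on $J$ exactly when $\omega^2$ is nontrivial on $K$. After smashing with $S^{\infty\lambda}$, Lemma 4.2 cancels all such summands of $W$. Hence, with $U=W^J$,
$$u_Ux\ \text{ maps to zero in }\ \tilde h^G_*(S^U\wedge S^{\infty\lambda}).\tag{4.2}$$
Applying $u_\lambda^b$ and the boundary map gives $u_U\tau_b(x)=0$. All cells of $E$ have isotropy group $J$, which acts trivially on $U$. So $u_U$ is an isomorphism on $h_*^G(E)$, and
$$\tau_b(\operatorname{Ind}_K^Gy)=0\quad\text{for all }b\ge1.\tag{4.3}$$
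Property (4.3) persists when $y$ is changed by a class induced from $J$.

*Step 2: a consequence of Lemma 4.3.* Suppose $v\in L_{\rm even}(\mathbb ZK)$ and $\tau_1(\operatorname{Ind}_K^Gv)=0$. We claim that $v$ can be changed by a class induced from $J$ so that $\operatorname{Res}_Jv=0$.

By Lemma 4.3, $[G:K]\operatorname{Res}_Jv=2[G:K]z$ for some $z$. So $\operatorname{Res}_Jv-2z$ is torsion, and it lies in $\{0,\kappa\}$. The Arf invariant of $\operatorname{Res}_Jv$ factors through the restriction $L_2(\mathbb ZC_2)\to L_2(\mathbb Z)$, which is zero because $\kappa$ generates $L_2(\mathbb ZC_2)$. Therefore $\operatorname{Res}_Jv=2z=\operatorname{Res}_J\operatorname{Ind}_J^Kz$, as claimed.

*Step 3: construction of $y_0$.* By Step 2 and Lemma 3.4, there is a class $y_0$, differing from $y$ by a class induced from $J$, with
$$\operatorname{Res}_Jy_0=0,\qquad u_\lambda y_0=a_\lambda y'\quad\text{for some }y'\in L_{n+2}(\mathbb ZK).$$
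By (4.1) and (4.3), $\tau_1(\operatorname{Ind}_K^Gy')=0$. Since $a_\lambda$ kills classes induced from $J$, Step 2 allows us to assume $\operatorname{Res}_Jy'=0$.

By Lemma 3.3, the class $a_\lambda y'=u_\sigma^2y_0$ has finite order. So a nonzero multiple of $y'$ comes from $h_{n+2}^K(S(\lambda))$. By (3.1) and (C), a nonzero multiple of $y'$ is induced from $J$.

Thus $\operatorname{Sign}y'$ vanishes off $J$ as well as on $J$. Hence $y'\in\{0,\kappa\}$, so $u_\sigma^2y_0=a_\lambda y'=0$. Lemma 3.3 now gives $u_\sigma y_0=0$.

*Step 4: the case $K\notin\mathcal K(W)$.* In this case $K$ acts trivially on $U$. Restricting (4.2) to $K$ shows that $\operatorname{Res}_Kx=[G:K]y$ comes from $h^K_n(E)$. Rationally that group is $L_n(\mathbb ZJ)$, so $\operatorname{Sign}y$ vanishes off $J$. Then $\operatorname{Sign}y_0=0$, so $y_0\in\{0,\kappa\}$ is itself induced from $J$. ∎

### Proof of Theorem 4.1

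Let $u_Wx=0$. We first show, by induction on $|G|$, that $\operatorname{Sign}x\in\Lambda_\varepsilon(W)_{(2)}$.

The class $(1-e)x$ is a $\mathbb Z_{(2)}$-combination of classes $\operatorname{Ind}_D^G\operatorname{Res}_Dx$ with $D<G$. These are covered by the inductive hypothesis, so assume $x=ex$.

Apply Proposition 4.4 down the chain from $G$ to $G_{\rm odd}$. At each stage we subtract a class in $\ker u_W$ whose multisignature lies in $\Lambda_\varepsilon(W)_{(2)}$. We are left with a class $x=ex$ that is induced from $G_{\rm odd}$ and satisfies $u_Wx=0$.

Lemma 4.2 with $K=G_{\rm odd}$ cancels all summands of $W$ that are nontrivial on $G_{\rm odd}$. Restricting to $G_{\rm odd}$ then gives $\operatorname{Res}_{G_{\rm odd}}x=0$. Hence $\operatorname{Sign}x=0$. This proves the $2$-local statement.

It remains to prove that $\operatorname{Sign}x\in\Lambda_\varepsilon(W)[\frac12]$ for integral $x\in\ker u_W$. We use the following fact: a virtual character of a cyclic group that is supported on a union of subgroups is a sum of virtual characters induced from those subgroups. Indeed, for a cyclic $p$-group the subgroups $\operatorname{Ind}R(D)$ form a chain of direct summands of the character ring. Taking tensor products, $R(G)$ has a basis such that every $\operatorname{Ind}_D^GR(D)$ is spanned by a subset of it. So every sum of these subgroups is saturated, and the fact follows from its rational version.

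By the $2$-local statement, $\operatorname{Sign}x$ is supported on $\bigcup_{K\in\mathcal K(W)}(K\smallsetminus K^2)$. Let $c_i\in R(G)[\frac12]$ be the indicator function of the elements whose $2$-part has order $2^i$. By the fact above,
$$c_i\operatorname{Sign}x=\sum_K\operatorname{Ind}_K^G\phi_K,\qquad\phi_K\in R(K)[\tfrac12],$$
where $K$ runs over the members of $\mathcal K(W)$ whose Sylow $2$-subgroup has order $2^i$. Replace $\phi_K$ by $\frac12c_i(\phi_K+\varepsilon\bar\phi_K)$. It then satisfies (N1), so it lies in $\mathcal N_\varepsilon(K)[\frac12]$. Summing over $i$ completes the proof. ∎

## 5. From the transfer to homeomorphisms

That one trivial summand suffices is shown in [HP1]. We include a proof in the form needed here.

**Lemma 5.1.** *If $W^G=0$ and $w=\dim W$, then $L^p_{n+w}(\mathcal C_W)\to L_{n+w}(\mathcal C_W)$ is injective.*

*Proof.* Let $B=K_{-1}(\mathbb ZG)$. Let $A\subseteq B$ be the sum of the images of $K_{-1}(\mathbb ZI)$, where $I$ runs over the isotropy groups of $S(W)$. By (A) and the cell filtration of $S(W)$, we have $K_{-1}(\mathcal C_W)=B/A$, and the lower K-groups vanish. The transfer in K-theory is the cone point inclusion [HP1], which here is the quotient map $B\to B/A$.

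By the Rothenberg sequence, we must show that $L_{n+w+1}(\mathcal C_W)$ maps onto the Tate group $\hat H^{n+w+1}(K_{-1}(\mathcal C_W))$. This group is $\hat H^{n+1}(B/A)$ for the untwisted involution. For even $w$ this is clear. For odd $w$, the representation $W$ contains the sign representation, and tensoring with the sign character acts as $-1$ on $B/A$.

It therefore suffices to show that both maps
$$L_{n+1}(\mathbb ZG)\to\hat H^{n+1}(B)\to\hat H^{n+1}(B/A)$$
are onto. The first is onto by the injectivity in (B). The second is onto if $\hat H^n(A)\to\hat H^n(B)$ is injective.

Localize at $2$ and split by the primitive idempotents $e_D$, for $D\le G_{\rm odd}$, of the Burnside ring. The subgroups with odd part $D$ form a chain. So $e_DA$ is either zero or $e_D\operatorname{Ind}_J^GK_{-1}(\mathbb ZJ)$ for a single subgroup $J$. Induction is injective on $K_{-1}(\mathbb ZJ)$, since this group is torsion-free. We therefore only need induction to be injective on $\hat H^n(K_{-1}(\mathbb ZJ))$.

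By (B) and Proposition 3.2(b),
$$\hat H^n(K_{-1}(\mathbb ZJ))=L_n(\mathbb ZJ)/L^p_n(\mathbb ZJ)\hookrightarrow R(J)/2.$$
Induction $R(J)/2\to R(G)/2$ is injective, which finishes the proof. ∎

**Proposition 5.2.** *In the setting of Theorem 1, $V_1\oplus W\sim V_2\oplus W$ if and only if both of the following hold:*

(a) *some $G$-homotopy equivalence $S(V_2)\to S(V_1)$ has quotient with zero normal invariant;*

(b) $\rho_{V_1}-\rho_{V_2}\in\Lambda_{(-1)^k}(W)$.

*Proof.* Put $n=2k$, and write $W=W_0\oplus\mathbb R^l$ with $W_0^G=0$ and $l\ge1$. The obstruction group in (F) is $L_*^{\langle1-l\rangle}(\mathcal C_{W_0})$, and the transfer factors through $L_*^p(\mathcal C_{W_0})$. By Lemma 5.1, the transfer of $x$ vanishes exactly when $u_Wx=0$.

All weights are $1$ modulo $4$, so every $G$-homotopy equivalence $S(V_2)\to S(V_1)$ has degree one. Elements of $\Lambda_\varepsilon(W)$ vanish at the identity. Necessity now follows from (F), (G) and Theorem 4.1.

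Conversely, assume (a) and (b), and let $x$ be the obstruction of a normal cobordism. By Theorem 4.1 there is $x_0\in\ker u_W$ such that $\operatorname{Sign}(x-x_0)$ vanishes away from $1$. Then $x-x_0$ has the same multisignature as the class induced from its augmentation in $L_n(\mathbb Z)$. By Proposition 3.2(a), $x-x_0$ comes from $L_n(\mathbb Z)$. Connected sum with closed Milnor or Kervaire surgery problems changes the obstruction to $x_0$. Now apply (F). ∎

We next show that (b) implies (a). This takes two computations.

## 6. Computations and the end of the proof

### Dimension six

**Proposition 6.1.** *Let $K$ have order $2m$ with $m$ even, and let $a\equiv b\equiv1\pmod4$ be prime to $m$. Then*
$$\psi^a\oplus\psi^b\oplus\sigma\oplus\mathbb R\ \sim\ \psi^{a+m}\oplus\psi^{b+m}\oplus\sigma\oplus\mathbb R$$
*in each of the following cases:*

* $m\equiv2\pmod4$;
* $m\equiv4\pmod8$ *and* $a\not\equiv b\pmod8$;
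* $8\mid m$ *and* $a\equiv b\pmod8$.

*Proof.* The products of the weights agree modulo $2m$, so the two three-dimensional lens spaces are homotopy equivalent. The normal invariant lies in $H^2(L^3;\mathbb Z/2)=\mathbb Z/2$. This group is detected by the codimension one Arf invariant in $L_3(\mathbb ZC_2)$, so the normal invariant of a homotopy equivalence is zero. By Proposition 5.2, it remains to show that the difference of the $\rho$-invariants lies in $\mathcal N_+(K)$.

In $\mathbb Z[X]/(X^m+1)$ put
$$F_a=-\frac{X^a+1}{X^a-1}=\sum_{j=1}^{m-1}X^{aj}=\sum_{j=1}^{m-1}s_a(j)X^j .$$
Here $s_a(j)=\operatorname{sgn}\sin(\pi a'j/m)$, where $aa'\equiv1\pmod{2m}$.

The difference of the $\rho$-invariants vanishes on $K^2$. Elsewhere it is $(F_aF_b)(X)-(F_aF_b)(-X)$, evaluated at $X=\psi$. So (N1) holds. For $0\le j<m$, we have $x_j=0$ if $j$ is even, and $x_j$ is the coefficient of $X^j$ in $F_aF_b$ if $j$ is odd. In particular $x_0=0$, and $x_{m/2}=0$ by (N1). So (N2) holds.

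We have $s_a(m-j)=s_a(j)$ and $s_a(m/2)=1$. Hence $(F_a-F_1)/2$ has an even number of odd coefficients. Since $F_1\equiv1+\sum_{j=0}^{m-1}X^j\pmod2$, it follows that $F_1(F_a-F_1)\equiv F_a-F_1\pmod 4$. Therefore
$$F_aF_b\equiv F_1^2+(F_a-F_1)+(F_b-F_1)\pmod4.$$
For odd $j$ this gives
$$x_j\equiv(2j-m)+(s_a(j)-1)+(s_b(j)-1)\pmod4.$$
All $x_j$ are even, so (N3) holds.

Condition (N4) is trivial unless $m/d$ is odd. In that case it reads
$$(-1)^{(1+m/2)\varphi(d)/2}\,\ell_d(a)\,\ell_d(b)=1,\qquad\ell_d(a)=\prod_{\substack{0<i<d/2\\(i,d)=1}}\operatorname{sgn}\sin\frac{\pi a'i}{d}.$$
The indices $i$ form a half-system for $\{\pm1\}$ in $(\mathbb Z/2d)^\times/\langle d-1\rangle$. As in Gauss's lemma, $\ell_d(a)=a'^{\,\varphi(d)/2}$ in this quotient.

If $d$ is not a power of $2$, this power is $1$ or $d-1$ modulo $2d$, so $\ell_d(a)=1$. If $d\geq4$ is a power of $2$, the power is $1$ for $a\equiv1\pmod8$ and $1+d\equiv-(d-1)$ for $a\equiv5\pmod 8$. So $\ell_d(a)$ is $1$ or $-1$ respectively. Finally, the first sign in the condition is $-1$ exactly when $d=4$. Thus (N4) holds in the three listed cases. ∎

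### Groups of order a power of two

Let $K$ have order $2m=2^l\ge8$. Let $F(K)$ be the free abelian group on the free irreducible real representations $\psi^a$, with $a\equiv1\pmod4$. With $\gamma\psi^a=\psi^{5a}$, we have $F(K)\cong\mathbb Z[\gamma]/(\gamma^{m/2}-1)$.

The kernel of restriction to $K^2$ is $(1-\gamma^{m/4})F(K)$, and the image of induction from $K^2$ is $(1+\gamma^{m/4})F(K)$. Put
$$T(K)=(1-\gamma)^2(1-\gamma^{m/4})F(K).$$
The ring $O=\mathbb Z[\gamma]/(\gamma^{m/4}+1)$ has a unique prime $\mathfrak p=(1-\gamma)$ over $2$. The kernel of restriction is a free $O$-module of rank one, in which $T(K)$ corresponds to $\mathfrak p^2$.

**Proposition 6.2.** *Let $G$ be a cyclic $2$-group of order at least $4$. Let $V_1,V_2$ be free of dimension $2k$, and let $W^G\ne0$. The following are equivalent:*

1. $V_1\oplus W\sim V_2\oplus W$;
2. $\rho_{V_1}-\rho_{V_2}\in\Lambda_{(-1)^k}(W)$;
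3. $V_1-V_2\in\bigoplus_{K\in\mathcal K(W),\,|K|\ge8}\operatorname{Ind}_K^GT(K)$.

*Proof.* Proposition 5.2 gives (1)⇒(2).

We can write uniquely $V_1-V_2=\sum_{|K|\ge8}\operatorname{Ind}_K^G\alpha_K$, where $\alpha_K=(1-\gamma^{m/4})\beta_K$ with $\beta_K\in O\otimes\mathbb Q$. Fix $K=\langle s\rangle$ and put $\zeta=\psi(s)$ and $\varpi=\zeta-1$. The image of $\operatorname{Res}_K(V_1-V_2)$ in $O$ is $c=2[G:K]\beta_K$.

The assignment $\psi^a\mapsto(\zeta^a+1)/(\zeta^a-1)$ defines a Galois-equivariant homomorphism $z:O\to\mathbb Z[\zeta]^\times$. It satisfies $z(c)=\rho_{V_1}(s)/\rho_{V_2}(s)$.

(2)⇒(3). We have $(\rho_{V_1}-\rho_{V_2})(s)=[G:K]\,y(s)$ for some $y=\sum x_j\psi^j\in\mathcal N_\varepsilon(K)$, with $y=0$ if $K\notin\mathcal K(W)$. The terms from other subgroups vanish at $s$. All $x_j$ are even by (N2) and (N3), and
$$y(s)=2\Bigl(x_0+i\,x_{m/2}+\sum_{0<j<m/2}x_j(\zeta^j+\varepsilon\zeta^{-j})\Bigr).$$
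Modulo $\varpi^4$, the number $\zeta^j\pm\zeta^{-j}$ is $0$ for even $j$ and $\zeta+\zeta^{-1}$ for odd $j$. So (N2), together with (N4) for $d=m$, gives $y(s)\equiv0\pmod{4\varpi^4}$. Hence $c$ lies in
$$I=\{c'\in O:\ z(c')\equiv1\bmod4[G:K]\varpi^4\}.$$
This is an ideal of $2$-power index, so it is a power of $\mathfrak p$. On the other hand,
$$\Bigl(\frac{\zeta+1}{\zeta-1}\Bigr)^2-\Bigl(\frac{\zeta^5+1}{\zeta^5-1}\Bigr)^2=\frac{4\zeta(\zeta^4-1)(\zeta^6-1)}{(\zeta-1)^2(\zeta^5-1)^2}=4\varpi^2\cdot\text{unit}.$$
By repeated squaring, $z(2^{h+1}(1-\gamma))-1$ is $2^{h+2}\varpi^2$ times a unit, for every $h\ge0$. Thus $I\not\supseteq2[G:K]\mathfrak p$, and so $I\subseteq2[G:K]\mathfrak p^2$. Therefore $\beta_K\in\mathfrak p^2$, that is, $\alpha_K\in T(K)$.

If $y=0$, the same argument applies with $[G:K]$ replaced by any power of $2$. It gives $c=0$, so $\alpha_K=0$.

(3)⇒(1). Every element of $T(K)$ is stably topologically trivial. For $|K|=8$, the generator $4(\psi-\psi^5)$ is the original example of [CS1]. For $|K|\ge16$ we have $\mathfrak p^2=(2,\gamma^2-1)$, so $T(K)$ is generated by the differences in the third case of Proposition 6.1.

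Homeomorphisms can be induced, so $V_1\oplus W'\sim V_2\oplus W'$ for some $W'$ with a trivial summand. By Proposition 5.2, condition (a) holds, and $\rho_{V_1}-\rho_{V_2}=\sum_K\operatorname{Ind}_K^Gy_K$ with $y_K\in\mathcal N_\varepsilon(K)$.

Suppose $|K|\le4$ or $\alpha_K=0$. Then the two $\rho$-invariants agree on the generators of $K$, so $y_K=0$. Thus condition (b) holds for $W$, and Proposition 5.2 gives (1). ∎

### Proof of Theorem 1

By Proposition 5.2, we need only show that (b) implies (a). Let $G_2$ be the Sylow $2$-subgroup of $G$.

Elements of $\Lambda_\varepsilon(W)$ vanish on $G_{\rm odd}$. By (G), the restrictions of $V_1$ and $V_2$ to $G_{\rm odd}$ are isomorphic as oriented representations.

By Theorem 4.1, condition (b) is preserved by restriction to $G_2$. Propositions 6.2 and 5.2 then give a $G_2$-homotopy equivalence $S(V_2)\to S(V_1)$ of degree one with zero normal invariant.

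Hence the products of the weights of $V_1$ and $V_2$ agree modulo $|G_{\rm odd}|$ and modulo $|G_2|$. So there is a $G$-homotopy equivalence $f:S(V_2)\to S(V_1)$ of degree one.

Equivariant maps between these free spheres are classified by their degree. The normal invariant of $f/G$ therefore vanishes on the two covers corresponding to $G_{\rm odd}$ and $G_2$. These covers have coprime degrees, and normal invariants lie in a generalized cohomology group. By transfer, the normal invariant of $f/G$ is zero. ∎

### Proof of Corollary 2

The set $\mathcal K(V_{>D})$ depends only on the dimensions of the $V(D')$. If the stated conditions hold, Theorem 1 therefore allows us to replace the summands $V(D)$ by $V'(D)$ one at a time.

Conversely, suppose $V\sim V'$. Then $V^D\sim V'^D$ for every $D$, so $\dim V(D)=\dim V'(D)$. Use downward induction on $D$. The conditions for larger subgroups give $V_{>D}\sim V'_{>D}$, by the first part. Hence $V(D)\oplus V_{>D}\sim V'(D)\oplus V_{>D}$. Apply Theorem 1 if $4\mid[G:D]$, and [HsP, MR] otherwise. ∎

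### Two examples

Following [HP2], let $\tilde R^{\rm free}_{\rm Top}(G)$ be the group of virtual free representations that restrict to zero on $G_{\rm odd}$, modulo stable topological equivalence.

**Corollary 6.3.**

(a) *For every odd $q>1$, $\tilde R^{\rm free}_{\rm Top}(C_{4q})\cong\mathbb Z/2$.*

(b) *For $r\ge2$, the group $\tilde R^{\rm free}_{\rm Top}(C_{2^r})$ has order $2^{\,2^{r-2}+r-3}$.*

*Proof.* (a) The group is generated by the classes $\chi^a-\chi^{a+2q}$. Each is nonzero by (F), since the two circles are not equivariantly homotopy equivalent. The sum of any two of these classes, equal or not, is zero by Proposition 6.1.

(b) Let $F_0$ denote the dimension-zero part of $F$, and let $H=G^2$. Restriction identifies $F_0(G)/(\operatorname{Ind}F_0(H)\oplus\ker\operatorname{Res})$ with $F_0(H)/2$, which has order $2^{2^{r-3}-1}$. Also $[\ker\operatorname{Res}:T(G)]=4$. The formula follows from Proposition 6.2 by induction from $r=2$. ∎

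These two families were also studied in [CSSW] and [CSSWW], and I claim no priority for the special cases.

## 7. Comparison with [HP2]

Theorem 1 contradicts some statements of [HP2]. None of the statements discussed below is used in our proofs. Numbering refers to the version of [HP2] dated February 2004.

**Theorem C.** Its proof uses Lemma 8.3 of [HP2]. That lemma asserts that, for complex $W$, the L-groups of the germ category $\mathcal C^{>\sigma}_{W\times\sigma,G}(\mathbb Z)$ are torsion, with the standard orientation.

This fails for $W\ne0$. Transfer the form $E_8$, induced to $\mathbb ZG$, and then restrict to the trivial group. The result is $|G|$ times a generator of $L_{w+1}(\mathcal C_{\mathbb R^{w+1}}(\mathbb Z))\cong\mathbb Z$, where $w=\dim W$. This group injects into the L-group of germs away from a line, because the inclusion of the line factors through a half-space. So the transferred class has infinite order.

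The conditions of Theorem C are in fact not sufficient. That theorem implies that twice any stably normally cobordant difference in $\tilde R^{\rm free}_{\rm Top}(G)$ is zero [HP2, Theorem 13.1(iii)]. Take $G=C_{32}$ and
$$\alpha=(1-\gamma)^3\chi=(\chi+3\chi^{25})-(3\chi^5+\chi^{125}).$$
The two products of weights are equal. The $l$-th power sums of the squared weights differ by $(1-25^l)^3$, which is $2$-adically divisible by $2^9l$. So the elementary symmetric functions of the squared weights agree modulo $2^9$. Hence $\alpha$ satisfies the sufficient condition $(A')$ for stable normal cobordism recalled in [HP2, §12].

However, for $2\alpha$ and $K=C_{16}$ we have $c=2(1-\gamma)^3\notin4\mathfrak p^2$. By Proposition 6.2, $2\alpha$ is not stably trivial.

**Theorem E.** It gives order $16$ for $\tilde R^{\rm free}_{\rm Top}(C_{16})$. Corollary 6.3(b) gives order $32$.

**Corollary 2.4 and Theorem D.** These exclude six-dimensional similarities for $C_{4q}$ under a class number hypothesis, contrary to [CSSW]. The proof detects a Whitehead torsion by the class of $-1$ in $H^1(\mathbb Z[\zeta_{4q}]^\times)$. But $-1$ is the image of a trivial unit, so this class does not detect an element of the Whitehead group.

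Proposition 6.1 shows that these similarities exist. For example, over $C_{12}$,
$$\rho_{2\chi}-\rho_{2\chi^5}=4(\chi^5+\chi^{-5})-4(\chi+\chi^{-1})\in\mathcal N_+(C_{12}).$$
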